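# The $L\log L$ inequality for singular Radon transforms and lacunary maximal functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maximal functions, maximal singular integrals and variation operators $W$ built from lacunary dilates of compactly supported measures whose Fourier transforms decay like a power. We prove that
$$\int \min(Wf,(Wf)^2)\le C\int|f|\ln(1+|f|).$$
Hence $W$ maps $L\log L$ into $L^1$ locally, and its $L^p$-norm is $O(1/(p-1))$ as $p\downarrow1$. This applies to the lacunary spherical maximal operator, which is not of weak type $(1,1)$. It also shows that the $L^p$-norm of the Hilbert transform along $(t,\dots,t^d)$ has exact order $p^2/(p-1)$. The inequality extends to homogeneous groups. Neither the class $L\log L$ nor the power decay can be weakened.

## 1 Introduction

Fix $a_1,\dots,a_d>0$. For $x\in\mathbb R^d$ and $t>0$ put
$$\delta_tx=(t^{a_1}x_1,\dots,t^{a_d}x_d),\qquad A=\delta_{1/2},\qquad \rho(x)=\max_j|x_j|^{1/a_j}.$$
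We equip $\mathbb R^d$ with the law of a homogeneous group in exponential coordinates. Thus the law is polynomial, $x^{-1}=-x$, each $\delta_t$ is an automorphism, and Lebesgue measure $\nu$ is invariant on both sides. Distances are measured by the quasi-metric $\rho(x^{-1}z)$. The main example is ordinary addition, which we call the *Euclidean case*.

We write $\|\cdot\|_{p\to p}$ for the operator norm on $L^p$, and $p'=p/(p-1)$. The letters $C,c$ denote positive constants that may change from line to line. Finally,
$$\Phi(t)=\min(t,t^2),\qquad \Psi(t)=t\ln(1+t),\qquad t\ge0 .$$

**Collection of operators.** Fix $b,L\ge1$. Let $\sigma_k$, $k\in\mathbb Z$, be complex measures supported in $\{\rho\le b\}$, each of total variation at most $L$. Define
$$R_kf(x)=\int f\big(x\,(A^ky)^{-1}\big)\,\sigma_k(\mathrm dy),\qquad Mf=\sup_{k\in\mathbb Z}|R_kf| .$$
Large values of $k$ correspond to small scales. For a sequence $z=(z_k)$ and $2<r<\infty$ put
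$$\|z\|_{v^r}=\sup\Big(\sum_j\Big|\sum_{k\in I_j}z_k\Big|^r\Big)^{1/r},\qquad \|z\|_{v^\infty}=\sup_I\Big|\sum_{k\in I}z_k\Big| .$$
Here $I$ runs over finite intervals of integers, and the first supremum is over finite families of disjoint such intervals. Set
$$V_rf(x)=\big\|(R_kf(x))_{k\in\mathbb Z}\big\|_{v^r},\qquad 2<r\le\infty .$$
When the $\sigma_k$ have mean zero, $V_\infty$ is the maximal truncation of the singular Radon transform $\sum_kR_k$, and $V_r$ is the $r$-variation of its truncations.

**Objectives.** The Hardy–Littlewood maximal operator and the Calderón–Zygmund operators satisfy
$$\int\Phi(|Wf|)\,\mathrm d\nu\le C\int\Psi(|f|)\,\mathrm d\nu. \tag{1.1}$$
This contains two classical facts: $Wf$ is locally integrable for $f\in L\log L$, and $\|W\|_{p\to p}=O(1/(p-1))$ as $p\downarrow1$. We ask whether (1.1) survives when the kernels are carried by curves, surfaces or other sets of measure zero.

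The $L^p$ theory of such operators goes back to Nagel, Rivière, Stein and Wainger for curves (see [15]) and to Calderón [1] and Coifman and Weiss for spheres. Duoandikoetxea and Rubio de Francia [6] treated general measures with Fourier decay. Jones, Seeger and Wright [8] proved variational estimates.

The classical proof of (1.1) integrates the weak type $(1,1)$ inequality over all levels. For singular measures the available substitutes have the form
$$\nu\{|Wf|>\lambda\}\le C\int\frac{|f|}{\lambda}\,\Theta\Big(\frac{|f|}\lambda\Big)\mathrm d\nu$$
with an unbounded function $\Theta$. Integration then gives local integrability on $L\log L\,\Theta(L)$ and a norm bound of order $p'\,\Theta(e^{p'})$. Writing $\log_j$ for the $j$-fold logarithm, one obtains the following.

| Operators | $\Theta$ | Norm bound as $p\downarrow1$ |
|---|---|---|
| the curve $(t,\dots,t^d)$, Christ and Stein [4] | $\log$ | $(p')^2$ |
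| curved hypersurfaces, including the parabola, Seeger, Tao and Wright [12, 13] | $\log_2$ | $p'\log p'$ |
| lacunary spheres, Cladek and Krause [5] | $\log_3\cdot\log_4^{1+\epsilon}$ | $p'\log_2p'\,(\log_3p')^{1+\epsilon}$ |

This route cannot reach (1.1), because Lai and Liu [9] recently proved that the lacunary spherical maximal operator is not of weak type $(1,1)$. Hardy spaces do not give (1.1) either. The spherical operator maps $H^1$ into $L^{1,\infty}$ (Christ [2]) but not into $L^1$. For general measures with Fourier decay even the $H^1\to L^{1,\infty}$ bound fails (Zhou [17]).

As far as we know, (1.1) has remained open in each of the three cases in the table. We prove it for all of them, using only a smoothing property of the measures.

**Assumptions imposed on the measures $\sigma_k$.** Fix $\gamma>0$ and an integer $n\ge1$. Write $\tilde\sigma(B)=\overline{\sigma(B^{-1})}$.

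**Assumption 1.** *We are in the Euclidean case, and $|\widehat{\sigma_k}(\xi)|\le L|\xi|^{-\gamma}$ for all $k$ and all $\xi\ne0$.*

**Assumption 2.** *For every $k$, each of the measures $(\sigma_k*\tilde\sigma_k)^{*n}$ and $(\tilde\sigma_k*\sigma_k)^{*n}$ has a density $h$ such that*
$$\int|h(yx)-h(x)|\,\mathrm dx\le L\rho(y)^\gamma\qquad\text{whenever }\rho(y)\le1 .$$

**Assumption 3.** *$\sigma_k(\mathbb R^d)=0$ for all $k$.*

Assumption 1 implies Assumption 2 with other constants. Indeed, if $2n\gamma>d+1$, then $|\widehat{\sigma_k}|^{2n}$ is the Fourier transform of a compactly supported Lipschitz function, with bounds uniform in $k$. Conditions like Assumption 2 are the usual replacement for Fourier decay on nilpotent groups; see Ricci and Stein [11] and Govindan Sheri, Hickman and Wright [7].

**Organization of the paper.** Section 2 states the inequality (Theorem 1), its optimality (Theorem 2) and the martingale result behind it (Theorem 3), and then turns to examples. The theorems are proved in Section 3. Two lemmas and the application to polynomial mappings are proved in the Appendix.

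## 2 Main results

### 2.1 Convolution case. Upper bounds

**Theorem 1.** *Suppose that Assumption 1 or Assumption 2 holds, and let $\int\Psi(|f|)\,\mathrm d\nu<\infty$. Then*
$$\int\Phi(Mf)\,\mathrm d\nu\le C\int\Psi(|f|)\,\mathrm d\nu .$$
*If Assumption 3 holds as well, then for every $2<r\le\infty$*
$$\int\Phi(V_rf)\,\mathrm d\nu\le C\int\Psi(|f|)\,\mathrm d\nu .$$
*The constants depend only on the group, its dilations, $b,L,\gamma,n$ and $r$.*

**Corollary 1.** *Under the corresponding assumptions of Theorem 1 the following hold.*

1) *For $W=M$ or $W=V_r$, and any set $B$ of finite measure,*
$$\int_BWf\,\mathrm d\nu\le\nu(B)+C\int|f|\ln(1+|f|)\,\mathrm d\nu .$$

2) *For $1<p\le2$ we have $\|V_r\|_{p\to p}\le C/(p-1)$. For $1<p<\infty$,*
$$\|M\|_{p\to p}\le \frac{Cp}{p-1},\qquad \|V_\infty\|_{p\to p}\le \frac{Cp^2}{p-1}.$$

3) *If $|f|\le1_B$, then $\nu\{V_\infty f>\lambda\}\le Ce^{-c\lambda}\nu(B)$ for all $\lambda\ge1$.*

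We add two comments.

**1⁰.** Nothing is assumed about the dimension or the geometry of the supports, and the measures may change with $k$. No smoothing is required of the total variations $|\sigma_k|$.

**2⁰.** Let $\sigma_k=\sigma$ satisfy Assumption 1, and let $A_\#\sigma$ be the image of $\sigma$ under $A$. Then $A_\#\sigma-\sigma$ satisfies Assumptions 1 and 3. Hence (1.1) also holds for the $r$-variation of the averages $R_kf$ themselves.

### 2.2 Convolution case. Lower bounds

**Theorem 2.** *Let $\sigma_k=\sigma$ for all $k$.*

1) *Let $\sigma$ be a compactly supported probability measure other than the point mass at the origin. Then $\|M\|_{p\to p}\ge cp/(p-1)$ for $1<p<\infty$. Moreover, (1.1) fails for $M$ if $\Psi$ is replaced by any function that vanishes at $0$ and is $o(t\ln t)$ at infinity.*

2) *Let $d=1$ and $a_1=1$. Let $\omega:[1,\infty)\to(0,1]$ be nonincreasing, with $t^\gamma\omega(t)\to\infty$ as $t\to\infty$ for every $\gamma>0$. Then there is a probability measure $\sigma$ on $[0,2]$ such that $|\widehat\sigma(\xi)|\le C\omega(|\xi|)$ for $|\xi|\ge1$ and*
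$$\sup_{1<p\le2}(p-1)\|M\|_{p\to p}=\infty .$$
*In particular, (1.1) fails for this measure.*

Thus, for every probability measure covered by Theorem 1, the norm of $M$ has the same order as that of the Hardy–Littlewood operator. No rate of decay slower than every power guarantees this.

### 2.3 General case

The argument does not use translation invariance. Let $(X,\nu)$ be a $\sigma$-finite measure space. Let $\mathcal D_k$, $k\in\mathbb Z$, be countable partitions of $X$, up to null sets, into *cells* of finite positive measure, with $\mathcal D_{k+1}$ refining $\mathcal D_k$. A cell is always considered together with its generation $k$, and it counts among its own descendants.

Let $E_k$ be the conditional expectation given $\mathcal D_k$, and put $D_k=E_k-E_{k-1}$.

**Assumption 4.** *$E_k\to I$ strongly on $L^2$ as $k\to\infty$, and $\inf_{Q\in\mathcal D_k}\nu(Q)\to\infty$ as $k\to-\infty$. There are a number $N\ge1$ and, for each cell $Q$, a measurable set $Q^*$ such that:*

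* *the set $Q^*$ and the parent of $Q$ both have measure at most $N\nu(Q)$;*
* *$P^*\subset Q^*$ whenever $P$ is a descendant of $Q$.*

**Theorem 3.** *Suppose that Assumption 4 holds. Let $\mathbb B$ be a Banach space, $J\subset\mathbb Z$ a finite set and $\varepsilon>0$. Let $T_k$, $k\in J$, be linear operators on $L^1+L^2$, bounded from $L^p$ to $L^p(\mathbb B)$ for $p=1,2$. Assume that*

(i) *$\|T_kh\|_1\le\|h\|_1$;*

(ii) *$T_kh$ vanishes outside $Q^*$ whenever $h$ vanishes outside a cell $Q\in\mathcal D_k$;*

(iii) *$\big\|\sum_{k\in J}T_kD_{k+s}h\big\|_2\le2^{-\varepsilon|s|}\|h\|_2$ for every $s\in\mathbb Z$.*

*Then for all $f\in L^1\cap L^\infty$*
$$\int\Phi\Big(\Big\|\sum_{k\in J}T_kf\Big\|_{\mathbb B}\Big)\mathrm d\nu\le C(N,\varepsilon)\int\Psi(|f|)\,\mathrm d\nu .$$

The proof uses a separate stopping time for each scale $k$. Starting from generation $k$, we follow the martingale $E_jf$ until its running maximum has grown by a factor of about $2^{\varepsilon(j-k)/2}$. Before that moment the decay in (iii) outweighs the growth. After it we use only (i).

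At a given point, the number of scales $k$ for which stopping occurs is at most a constant times the logarithm of the maximal function. This count covers all levels at once. Integrating a weak type estimate, by contrast, incurs a loss at each level separately.

### 2.4 Examples

Normalized surface measure on the unit sphere of $\mathbb R^d$, $d\ge2$, satisfies Assumption 1 with $\gamma=(d-1)/2$. Take $a_1=\dots=a_d=1$. By Corollary 1 and Theorem 2, the lacunary spherical maximal operator maps $L\log L$ into $L^1$ locally, and its norm on $L^p$ has exact order $p/(p-1)$.

Next, let $P:\mathbb R^m\to\mathbb R^d$ be a polynomial mapping. Let $K\in C^1(\mathbb R^m\setminus\{0\})$ satisfy
$$|K(t)|+|t||\nabla K(t)|\le2|t|^{-m},\qquad\int_{u<|t|<v}K(t)\,\mathrm dt=0\quad(0<u<v).$$
Put
$$M_Pf(x)=\sup_{v>0}\frac1{v^m}\int_{|t|<v}|f(x-P(t))|\,\mathrm dt,\qquad T_P^*f(x)=\sup_{0<u<v}\Big|\int_{u<|t|<v}f(x-P(t))K(t)\,\mathrm dt\Big| .$$

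**Proposition 1.** *Let $1<p<\infty$.*

1) *We have $\|M_P\|_{p\to p}\le Cp/(p-1)$ and $\|T^*_P\|_{p\to p}\le Cp^2/(p-1)$, where $C$ depends only on $m$ and the degree of $P$.*

2) *The operator $Hf(x)=\mathrm{p.v.}\int f(x_1-t,\dots,x_d-t^d)\,\mathrm dt/t$ satisfies*
$$c_d\,\frac{p^2}{p-1}\le\|H\|_{p\to p}\le C_d\,\frac{p^2}{p-1}.$$

## 3 Proof of Theorems 1–3

We quote two known results.

**1⁰.** The first is Theorem 11 of Christ [3], applied to a homogeneous group. We repeat generations where necessary, so that generation $k$ has size about $2^{-k}$.

**Lemma 1.** *There are nested partitions $\mathcal D_k$ of $\mathbb R^d$, up to null sets, and a number $\kappa>0$ with the following properties. Each $Q\in\mathcal D_k$ has diameter at most $C2^{-k}$ and contains a ball of radius $c2^{-k}$. Moreover,*
$$\nu\{x\in Q:\operatorname{dist}(x,Q^c)\le t2^{-k}\}\le Ct^\kappa\nu(Q),\qquad t>0 .$$

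These partitions satisfy Assumption 4 with $Q^*=\{x:\operatorname{dist}(x,Q)\le b2^{-k}\}$.

**2⁰.** The second is Doob's inequality for $r=\infty$ and Lépingle's inequality [10] for $r<\infty$, applied on each cell of a sufficiently early generation.

**Lemma 2.** *Let $2<r\le\infty$. Let $g_j\in L^2$ satisfy $g_j=D_jg_j$, with only finitely many $g_j$ nonzero. Then*
$$\big\|\,\|(g_j)\|_{v^r}\big\|_2\le C_r\Big(\sum_j\|g_j\|_2^2\Big)^{1/2}.$$

Since $\sqrt\Phi$ is concave and vanishes at $0$, we also have
$$\Phi(u+v)\le2\Phi(u)+2\Phi(v),\qquad\Phi(\lambda u)\le\lambda^2\Phi(u)\quad(\lambda\ge1). \tag{3.1}$$

### 3.1 Proof of Theorem 1

We deduce Theorem 1 from Theorem 3, which is proved independently in Section 3.3.

#### 3.1.1 Auxiliary lemma

The following comparison of averages with martingales is of a standard kind; compare [8].

**Lemma 3.** *Under Assumptions 2 and 3 there is $\varepsilon>0$ such that*
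$$\|D_{k+m}R_kD_{k+s}\|_{2\to2}\le C2^{-\varepsilon(|m|+|s|)},\qquad k,m,s\in\mathbb Z .$$

#### 3.1.2 Proof of Theorem 1

We may suppose that Assumption 2 holds.

**1⁰.** Suppose that Assumption 3 holds too. Fix a finite interval $J$. Let $\mathbb B=\mathbb C^J$, with the norm $\|\cdot\|_{v^r}$ and the standard basis $(e_k)$. Put $T_kh=(R_kh)e_k$. Then (ii) holds, and $\|T_kh\|_1\le L\|h\|_1$.

To check (iii), write
$$R_kD_{k+s}h=\sum_{m\in\mathbb Z}D_{k+m}R_kD_{k+s}h .$$
For fixed $m$, the terms on the right form a martingale difference sequence in $k$. By Lemmas 2 and 3,
$$\Big\|\sum_{k\in J}T_kD_{k+s}h\Big\|_2\le C\sum_m2^{-\varepsilon(|m|+|s|)}\Big(\sum_k\|D_{k+s}h\|_2^2\Big)^{1/2}\le C2^{-\varepsilon|s|}\|h\|_2 .$$
After dividing the $T_k$ by a constant we may apply Theorem 3. In view of (3.1),
$$\int\Phi\big(\|(R_kf)_{k\in J}\|_{v^r}\big)\,\mathrm d\nu\le C\int\Psi(|f|)\,\mathrm d\nu \tag{3.2}$$
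for $f\in L^1\cap L^\infty$, with $C$ independent of $J$.

If only $\int\Psi(|f|)\,\mathrm d\nu<\infty$, the functions $f1_{\{1/j\le|f|\le j\}}$ belong to $L^1\cap L^\infty$ and converge to $f$ in $L^1+L^2$. Along a subsequence, their images under each $R_k$, $k\in J$, converge almost everywhere. So (3.2) extends to $f$ by Fatou's lemma. Letting $J\uparrow\mathbb Z$ proves the assertion for $V_r$.

**2⁰.** We turn to $M$. Let $\varphi$ be a smooth probability density supported in $\{\rho\le b\}$. Let $P_k$ be the operator $R_k$ built from $\varphi$. Put
$$\sigma_k'=\sigma_k-\sigma_k(\mathbb R^d)\varphi,\qquad\sigma''_k=A_\#\varphi-\varphi .$$
Both families satisfy Assumption 3.

They also satisfy Assumption 2, with other constants. To see this, expand the convolution powers. Every term containing a smooth factor is a Lipschitz function, with uniform bounds on its support and Lipschitz constant. The only other term, which occurs for $\sigma'_k$, is the corresponding convolution power for $\sigma_k$.

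The second family generates the operators $P_{k+1}-P_k$. Since $f\in L^1+L^2$, we have $P_kf\to0$ uniformly as $k\to-\infty$. With the obvious notation, it follows that
$$Mf\le V_\infty'f+L\sup_k|P_kf|\le V_\infty'f+LV_\infty''f .$$
Step 1⁰ and (3.1) complete the proof. ∎

#### 3.1.3 Proof of Corollary 1

**1⁰.** The first assertion follows from $t\le1+\Phi(t)$.

Let $1<p<2$. We have $\Psi(u)\le u^2$, and also $\Psi(u)\le u(1+\ln u)$ for $u\ge1$. Hence
$$\int_0^\infty\Phi(t/\lambda)\lambda^{p-1}\mathrm d\lambda=\frac{t^p}{(p-1)(2-p)},$$
$$\int_0^\infty\Psi(t/\lambda)\lambda^{p-1}\mathrm d\lambda\le t^p\Big[\frac1{2-p}+\frac1{p-1}+\frac1{(p-1)^2}\Big]=\frac{t^p}{(p-1)^2(2-p)}.$$
Apply (1.1) to $f/\lambda$ and integrate against $\lambda^{p-1}\mathrm d\lambda$. This gives
$$\|Wf\|_p^p\le\frac C{p-1}\|f\|_p^p. \tag{3.3}$$
For $p=2$, multiply by $\lambda^2$ instead and let $\lambda\to\infty$.

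This proves the second assertion for $p\le2$. For $M$ and $p>2$, interpolate with $\|M\|_{\infty\to\infty}\le L$.

**2⁰.** Consider $V_\infty$ for $p\ge2$. By monotone convergence we may suppose that only finitely many $\sigma_k$ are nonzero. Put $T=\sum_kR_k$. Its adjoint is built from the measures $\tilde\sigma_k$, which satisfy the same assumptions. So (3.3) and duality give $\|T\|_{p\to p}\le Cp$.

For every $j\in\mathbb Z$,
$$\sum_{k\le j}R_kf=E_jTf+\sum_{m\ge0}(I-E_j)R_{j-m}f-\sum_{m\ge1}E_jR_{j+m}f. \tag{3.4}$$
By Doob's inequality, $\|\sup_j|E_jTf|\|_p\le Cp\|f\|_p$. For $m\ge0$, Lemma 3 yields
$$\|(I-E_{k+m})R_kf\|_2+\|E_{k-m}R_kf\|_2\le C2^{-\varepsilon m}\sum_s2^{-\varepsilon|s|}\|D_{k+s}f\|_2 .$$
Take the $\ell^2$-norm in $k$. It follows that the maps
$$f\mapsto((I-E_j)R_{j-m}f)_j,\qquad f\mapsto(E_jR_{j+m}f)_j$$
have norm at most $C2^{-\varepsilon m}$ from $L^2$ to $L^2(\ell^\infty)$. From $L^\infty$ to $L^\infty(\ell^\infty)$ they have norm at most $2L$.

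By interpolation, their norms from $L^p$ to $L^p(\ell^\infty)$ are at most $C2^{-2\varepsilon m/p}$. These numbers sum to $O(p)$, so (3.4) gives $\|V_\infty\|_{p\to p}\le Cp$.

**3⁰.** If $|f|\le1_B$, then $\nu\{V_\infty f>\lambda\}\le(Cp/\lambda)^p\nu(B)$ for all $p\ge2$. Choose $p=\max(2,\lambda/(eC))$. ∎

### 3.2 Proof of Theorem 2

**1⁰. Proof of the first assertion.** Let $U=\{\rho\le1\}$. Choose a compact set $F\not\ni0$ with $\sigma(F)>0$. Then choose $j_0\ge0$ such that the compact set $F_1=(A^{j_0}U)\cdot F$ does not contain $0$. For $j>j_0$ put $f=1_{A^jU}/\nu(A^jU)$. By Fubini's theorem,
$$\int_{A^kF_1}R_kf\,\mathrm d\nu\ge\sigma(F),\qquad0\le k\le j-j_0 .$$
The function $\rho$ is bounded above and away from zero on $F_1$. Hence the sets $A^kF_1$, $k\ge0$, have bounded overlap and lie in a fixed ball $B$. Therefore
$$\int_BMf\,\mathrm d\nu\ge c(j-j_0).$$

On the other hand, $\|f\|_1=1$, and the only nonzero value of $f$ is at most $2^{Cj}$. The choice $j=j_0+\lceil p'\rceil$ gives $\|f\|_p\le C$ and $\|Mf\|_p\ge cp'$.

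If $\Psi_1(0)=0$ and $\Psi_1(t)=o(t\ln t)$, then $\int\Psi_1(f)\,\mathrm d\nu=o(j)$. But $\int\Phi(Mf)\,\mathrm d\nu\ge c(j-j_0)-\nu(B)$, so (1.1) fails with $\Psi_1$.

**2⁰. Proof of the second assertion.** For a large even integer $j$ put
$$q=\lceil j\,\omega(4^j)^{-2}\rceil,\qquad\delta=2^{-j},\qquad\Pi=qj\delta .$$
The hypothesis on $\omega$ gives $\ln(qj)=o(j)$. In particular, $\Pi\le2^{-j/2}$ for large $j$.

Let $t_1,\dots,t_q$ be independent and uniform on $[0,1]$. Let $\mu_j$ be the average of the uniform probability measures on the intervals $[t_l,t_l+\delta]$.

**2⁰a.** Put
$$Z(\xi)=\frac1q\sum_le^{-i\xi t_l}-\int_0^1e^{-i\xi t}\,\mathrm dt .$$
This function is $2$-Lipschitz. Hoeffding's inequality gives $\mathbb P\{|Z(\xi)|>4\sqrt{j/q}\}\le4e^{-4j}$ for each $\xi$. Take a union bound over a grid of step $1/q$ in $[-4^j,4^j]$. With probability tending to one, $|Z|\le6\omega(4^j)$ on this interval, and then
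$$|\widehat{\mu_j}(\xi)|\le2/|\xi|+6\omega(|\xi|),\qquad1\le|\xi|\le4^j .$$
For $|\xi|>4^j$ we always have $|\widehat{\mu_j}(\xi)|\le2/(\delta|\xi|)\le2|\xi|^{-1/2}$. Thus, with probability tending to one,
$$|\widehat{\mu_j}(\xi)|\le C\omega(|\xi|),\qquad|\xi|\ge1, \tag{3.5}$$
where $C$ depends only on $\omega$.

**2⁰b.** Let $\chi$ be the indicator of $\Pi\mathbb Z+[0,\delta]$, and put
$$G(x)=\sum_{k=1}^{j/2}\sum_{l=1}^q\chi(x-2^{-k}t_l).$$
Write $\langle\cdot\rangle$ for the mean over a period. Then $\langle\chi\rangle=1/(qj)$ and $\langle G\rangle=1/2$.

Let $(k,l)\ne(k',l')$. The variable $2^{-k}t_l-2^{-k'}t_{l'}$ is uniform on an interval of length at least $2^{-j/2}\ge\Pi$, after conditioning on $t_{l'}$ if $l\ne l'$. So its density modulo $\Pi$ is at most $2/\Pi$. Each off-diagonal term of $\mathbb E\langle G^2\rangle$ is therefore at most $2\langle\chi\rangle^2$, and
$$\mathbb E\langle G^2\rangle\le\tfrac12+2\cdot\tfrac14=1 .$$
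Fix a realization for which (3.5) holds and $\langle G^2\rangle\le2$. By the Cauchy–Schwarz inequality, $\langle1_{\{G\ge1\}}\rangle\ge1/8$.

**2⁰c.** Let $M_j$ be the maximal operator of $\mu_j$. Let $f$ be the indicator of $(\Pi\mathbb Z+[-\delta,\delta])\cap[-2,2]$, so that $\|f\|_p^p\le C/(qj)$.

If $x\in[0,1]$ and $\chi(x-2^{-k}t_l)=1$, then $f(x-2^{-k}y)=1$ for all $y\in[t_l,t_l+\delta]$. Hence $M_jf\ge1/q$ on a set of measure at least $1/16$. Taking $p'=\ln(qj)$, we obtain
$$(p-1)\|M_j\|_{p\to p}\ge\frac c{p'}\,j\,(qj)^{-1/p'}\ge\frac{cj}{\ln(qj)}\longrightarrow\infty .$$

Choose $j_1<j_2<\dots$ so that the last quotient is at least $4^i$ for $j=j_i$. Put $\sigma=\sum_{i\ge1}2^{-i}\mu_{j_i}$. This measure satisfies (3.5), and $Mf\ge2^{-i}M_{j_i}f$ for $f\ge0$. So $(p-1)\|M\|_{p\to p}$ is unbounded on $(1,2]$. Since (1.1) implies (3.3), the inequality (1.1) fails. ∎

### 3.3 Proof of Theorem 3

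#### 3.3.1 Auxiliary lemma

The counting step is a discrete form of the rising sun lemma of F. Riesz.

**Lemma 4.** *Let $(\ell_k)_{k\in\mathbb Z}$ be a nondecreasing sequence with values in $[0,\ell]$, and let $\eta>0$. Then*
$$\#\{k:\ \ell_j-\ell_k>\eta(j-k)\ \text{for some }j>k\}\le\ell/\eta .$$

#### 3.3.2 Proof of Theorem 3

By linearity and (3.1) we may assume that $f\ge0$. Put
$$\mathcal I=\int\Psi(f)\,\mathrm d\nu,\qquad\eta=\frac\varepsilon2,\qquad S_s=\sum_{k\in J}T_kD_{k+s},$$
and write $f_j=E_jf$, $f_\infty=f$ and $d_j=D_jf$. By Assumption 4, $E_k\to0$ strongly on $L^2$ as $k\to-\infty$. Hence $f=\sum_jd_j$ in $L^2$.

Below, constants depend only on $N$ and $\varepsilon$. We shall show that
$$\sum_{k\in J}T_kf=G_1+G_2,\qquad\text{where}\quad\|G_1\|_1+\|G_2\|_2^2\le C\mathcal I. \tag{3.6}$$
This suffices, because $\Phi(u+v)\le2u+2v^2$ by (3.1).

**1⁰. Levels.** This step is the classical atomic decomposition of a regular martingale. Define
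$$\ell_k(x)=\min\Big\{i\in\{0,1,2,\dots\}:\ \sup_{j\le k}f_j(x)\le2^i\Big\},\qquad\ell=\sup_k\ell_k .$$
The function $\ell_k$ is constant on the cells of $\mathcal D_k$ and is nondecreasing in $k$. It vanishes identically for all sufficiently negative $k$, since $f\in L^1$. The function $\ell$ is bounded, since $f\in L^\infty$.

For $i\ge1$ put
$$\tau_i=\inf\{k:\ell_k\ge i\},\qquad\Omega_i=\{\tau_i<\infty\}=\{\ell\ge i\}.$$
Thus $\tau_i$ is the first $k$ with $f_k>2^{i-1}$. The set $\Omega_i$ is the disjoint union of the *stopping cells of level $i$*, namely the cells $Q\in\mathcal D_k$, $k\in\mathbb Z$, on which $\tau_i=k$. Since $f_k\le Nf_{k-1}$, the mean of $f$ over such a cell lies in $(2^{i-1},N2^{i-1}]$. Hence
$$2^{i-1}\nu(\Omega_i)\le\int_{\Omega_i}f\,\mathrm d\nu\le N2^{i-1}\nu(\Omega_i).$$
The left inequality implies $2^{i-2}\nu(\Omega_i)\le\int_{\{f>2^{i-2}\}}f\,\mathrm d\nu$. Summing over $i$, and then using the right inequality, we get
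$$\sum_{i\ge1}2^i\nu(\Omega_i)\le C\mathcal I,\qquad\int f\ell\,\mathrm d\nu=\sum_{i\ge1}\int_{\Omega_i}f\,\mathrm d\nu\le C\mathcal I. \tag{3.7}$$

For $i\ge0$ put
$$u_i=\sum_j1_{\{\ell_{j-1}=i\}}d_j .$$
Then $f=\sum_iu_i$, and this sum is finite. We have $u_0=f_{\tau_1}$, and $u_i=f_{\tau_{i+1}}-f_{\tau_i}$ for $i\ge1$. Moreover, $0\le f_{\tau_i}\le N2^{i-1}$ almost everywhere, and $f_{\tau_i}=f\le2^{i-1}$ outside $\Omega_i$. Therefore
$$\|u_0\|_2^2\le\int_{\{f\le1\}}f^2\,\mathrm d\nu+N^2\nu(\Omega_1)\le C\mathcal I,\qquad\|u_i\|_2^2\le N^24^i\nu(\Omega_i)\quad(i\ge1). \tag{3.8}$$

Let $\Omega_i^*$ be the union of the sets $Q^*$ over the stopping cells of level $i$. Then $\nu(\Omega_i^*)\le N\nu(\Omega_i)$. The set $\{\ell_k\ge i\}$ is a union of cells of $\mathcal D_k$, each of which descends from a stopping cell of level $i$. By (i), (ii) and Assumption 4, for $h\in L^1$ and $i\ge1$,
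$$h=0\ \text{outside}\ \{\ell_k\ge i\}\quad\Longrightarrow\quad T_kh=0\ \text{outside}\ \Omega_i^*. \tag{3.9}$$

**2⁰. One stopping time for each scale.** For $k\in J$ define
$$\theta_k=\inf\{j>k:\ \ell_j-\ell_k>\eta(j-k)\}.$$
This is a stopping time. In the argument of $T_k$ we use the decomposition
$$f=(f-f_{\theta_k})+f_k+(f_{\theta_k}-f_k). \tag{3.10}$$
We treat the three terms in turn.

**2⁰a. After stopping.** The function $f-f_{\theta_k}$ vanishes on $\{\theta_k=\infty\}$. On $\{\theta_k<\infty\}$ the nonnegative functions $f$ and $f_{\theta_k}$ have the same integral. Lemma 4, applied at each point, gives $\sum_k1_{\{\theta_k<\infty\}}\le\ell/\eta$. So (i) and (3.7) yield
$$\sum_{k\in J}\|T_k(f-f_{\theta_k})\|_1\le2\int f\sum_{k\in J}1_{\{\theta_k<\infty\}}\,\mathrm d\nu\le\frac2\eta\int f\ell\,\mathrm d\nu\le C\mathcal I. \tag{3.11}$$

**2⁰b. Up to generation $k$.** Put
$$S=\sum_{k\in J}T_kE_k=\sum_{s\le0}S_s .$$
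By (iii), $\|S\|_{2\to2}\le C$. The contribution of the second term in (3.10) is $Sf=\sum_iSu_i$.

For $i\ge1$, the function $E_ku_i=\sum_{j\le k}1_{\{\ell_{j-1}=i\}}d_j$ vanishes outside $\{\ell_k\ge i\}$. By (3.9), $Su_i$ vanishes outside $\Omega_i^*$. The Cauchy–Schwarz inequality, (3.7) and (3.8) now give
$$\|Su_0\|_2^2\le C\mathcal I,\qquad\sum_{i\ge1}\|Su_i\|_1\le C\sum_{i\ge1}\nu(\Omega_i^*)^{1/2}\|u_i\|_2\le C\sum_{i\ge1}2^i\nu(\Omega_i)\le C\mathcal I. \tag{3.12}$$

**2⁰c. Between generation $k$ and stopping.** In $L^2$ we have
$$f_{\theta_k}-f_k=\sum_{s\ge1}1_{\{\theta_k\ge k+s\}}d_{k+s}.$$
For $i\ge0$ and $s\ge1$ put
$$B_{k,i,s}=\{\ell_k=i,\ \theta_k\ge k+s\},\qquad h_{i,s}=\sum_{k\in J}1_{B_{k,i,s}}d_{k+s}.$$
The set $B_{k,i,s}$ is a union of cells of $\mathcal D_{k+s-1}$. Hence $D_{k+s}h_{i,s}=1_{B_{k,i,s}}d_{k+s}$ for $k\in J$, and
$$\sum_{k\in J}T_k(f_{\theta_k}-f_k)=\sum_{i\ge0}\sum_{s\ge1}S_sh_{i,s}. \tag{3.13}$$

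On $B_{k,i,s}$ no stopping has occurred by generation $k+s-1$. So $i\le\ell_{k+s-1}\le i+\eta s$ on this set. By orthogonality of martingale differences,
$$\|h_{i,s}\|_2^2\le\sum_j\int1_{\{i\le\ell_{j-1}\le i+\eta s\}}d_j^2\,\mathrm d\nu=\sum_{i\le m\le i+\eta s}\|u_m\|_2^2. \tag{3.14}$$

Let $i=0$. By (3.7) and (3.8), the right side of (3.14) is at most $C2^{\eta s}\mathcal I$. Thus (iii) gives
$$\Big\|\sum_{s\ge1}S_sh_{0,s}\Big\|_2\le C\sum_{s\ge1}2^{-\varepsilon s+\eta s/2}\,\mathcal I^{1/2}\le C\mathcal I^{1/2}. \tag{3.15}$$

Let $i\ge1$. Since $\Omega_m\subset\Omega_i$ for $m\ge i$, (3.8) and (3.14) give
$$\|h_{i,s}\|_2\le C2^{i+\eta s}\nu(\Omega_i)^{1/2}.$$
Also $B_{k,i,s}\subset\{\ell_k\ge i\}$, so $S_sh_{i,s}$ vanishes outside $\Omega_i^*$ by (3.9). By the Cauchy–Schwarz inequality, (iii) and (3.7),
$$\sum_{i\ge1}\sum_{s\ge1}\|S_sh_{i,s}\|_1\le C\sum_{i\ge1}\sum_{s\ge1}2^{-(\varepsilon-\eta)s}\,2^i\nu(\Omega_i)\le C\mathcal I. \tag{3.16}$$

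**3⁰. Conclusion.** Put
$$G_2=Su_0+\sum_{s\ge1}S_sh_{0,s},\qquad G_1=\sum_{k\in J}T_k(f-f_{\theta_k})+\sum_{i\ge1}Su_i+\sum_{i\ge1}\sum_{s\ge1}S_sh_{i,s}.$$
By (3.10) and (3.13), $G_1+G_2=\sum_{k\in J}T_kf$. The bounds (3.11), (3.12), (3.15) and (3.16) prove (3.6). ∎

## 4 Appendix

### 4.1 Proof of Lemma 3

It suffices to find $\varepsilon>0$ such that
$$\|R_kD_j\|_{2\to2}\le C2^{-2\varepsilon|j-k|},\qquad j,k\in\mathbb Z. \tag{4.1}$$
Indeed, $R_k^*$ is built from $\tilde\sigma_k$, so the same bound then holds for $D_jR_k=(R_k^*D_j)^*$. The lemma follows by taking the geometric mean of the two bounds.

Let $g=D_jg$ and $\|g\|_2=1$.

**1⁰.** Suppose that $j\le k$. The function $g$ is constant on the cells of $\mathcal D_j$. Let $\Gamma$ be the set of points within distance $b2^{-k}$ of the complement of their own cell in $\mathcal D_j$. By Assumption 3,
$$R_kg(x)=\int[g(z)-g(x)]\,\sigma_k(\mathrm dy),\qquad z=x(A^ky)^{-1}.$$
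The integrand vanishes if $x$ and $z$ lie in the same cell. Otherwise both points lie in $\Gamma$. By Minkowski's inequality and Lemma 1,
$$\|R_kg\|_2\le2L\|g1_\Gamma\|_2\le C2^{-\kappa(k-j)/2}.$$

**2⁰.** Suppose that $j>k$. Put $Y=R_k^*R_k$, and let $h$ be the density of $(\sigma_k*\tilde\sigma_k)^{*n}$. Then
$$Y^nu(x)=\int u(z)h_k(z^{-1}x)\,\mathrm dz,\qquad h_k(x)=(\det A)^{-k}h(A^{-k}x).$$
Choose a point in each cell of $\mathcal D_{j-1}$, and let $c(z)$ be the point chosen in the cell containing $z$.

For $u\in L^1$, the function $D_ju$ has mean zero on each of these cells. In $Y^nD_ju$ we may therefore replace the kernel by $h_k(z^{-1}x)-h_k(c(z)^{-1}x)$. The estimate in Assumption 2 holds for all $y$ with a larger constant, since $\|h\|_1\le L^{2n}$. Hence
$$\int|h_k(z^{-1}x)-h_k(c(z)^{-1}x)|\,\mathrm dx\le C\big(2^k\rho(c(z)^{-1}z)\big)^\gamma\le C2^{-\gamma(j-k)} .$$
Thus $\|Y^nD_j\|_{1\to1}\le C2^{-\gamma(j-k)}$. Also $\|Y^nD_j\|_{\infty\to\infty}\le2L^{2n}$. Interpolation gives $\|Y^nD_j\|_{2\to2}\le C2^{-\gamma(j-k)/2}$.

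The operator $Y$ is positive semidefinite on $L^2$. By the spectral theorem and Jensen's inequality,
$$\|R_kg\|_2^{2n}=\langle Yg,g\rangle^n\le\langle Y^ng,g\rangle\le C2^{-\gamma(j-k)/2}.$$
This proves (4.1). ∎

### 4.2 Proof of Lemma 4

Let $F$ be a finite nonempty subset of the set being counted. Put $k_1=\min F$ and choose $j_1>k_1$ with $\ell_{j_1}-\ell_{k_1}>\eta(j_1-k_1)$. Let $k_2$ be the least element of $F$ with $k_2\ge j_1$, choose $j_2$ in the same way, and continue until $F$ is exhausted.

The intervals $[k_m,j_m)$ are disjoint and cover $F$. Since the sequence is nondecreasing,
$$\eta\,\#F\le\eta\sum_m(j_m-k_m)\le\sum_m(\ell_{j_m}-\ell_{k_m})\le\ell .\qquad∎$$

### 4.3 Proof of Proposition 1

**1⁰. Proof of the first assertion.** We use the standard lifting to monomials; see Stein [14, Chapter XI]. Let $q\ge1$ be an upper bound for the degree of $P$. Put $P_0(t)=(t^\alpha)_{1\le|\alpha|\le q}$, with dilation exponents $a_\alpha=|\alpha|$. Then $P_0(2^{-k}t)=A^kP_0(t)$.

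Let $\sigma_k$ and $\sigma^+$ be the images under $P_0$ of the measures
$$2^{-km}K(2^{-k}t)1_{\{1/2<|t|\le1\}}\,\mathrm dt\qquad\text{and}\qquad1_{\{1/2<|t|\le1\}}\,\mathrm dt .$$
The van der Corput estimate of Stein and Wainger [16, Proposition 2.1] states that
$$\Big|\int_{U}e^{i\xi\cdot P_0(t)}\phi(t)\,\mathrm dt\Big|\le C_{m,q}|\xi|^{-1/q}\sup_{|t|\le1}\big(|\phi(t)|+|\nabla\phi(t)|\big)$$
for every convex subset $U$ of the unit ball and every $\phi\in C^1$. Cut off the amplitudes smoothly near the origin, and write the annulus as a difference of two balls. It follows that $\sigma_k$ and $\sigma^+$ satisfy Assumption 1 with $\gamma=1/q$. The $\sigma_k$ also satisfy Assumption 3.

Let $M^+$ be the maximal operator of $\sigma^+$. Splitting into dyadic annuli gives
$$M_{P_0}f\le CM^+|f|,\qquad T^*_{P_0}f\le V_\infty f+CM^+|f| .$$
Corollary 1 now proves the assertion for $P_0$.

For general $P$ we may assume, after a translation, that $P=\Lambda P_0$ with $\Lambda$ linear. Let $W_P$ be either of the two operators, with the supremum restricted to $v\le v_0$. Put $w_0=\max_{|t|\le v_0}|P_0(t)|$. For $w>0$ define
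$$F_x(z)=f(x+\Lambda z)1_{\{|z|\le w+w_0\}} .$$
Then $W_Pf(x+\Lambda z)=W_{P_0}F_x(z)$ for $|z|\le w$. Take $p$-th powers and integrate over $x\in\mathbb R^d$ and $|z|\le w$. Letting $w\to\infty$ gives $\|W_P\|_{p\to p}\le\|W_{P_0}\|_{p\to p}$. Finally, let $v_0\to\infty$.

**2⁰. Proof of the second assertion.** The upper bound follows from the first assertion.

For the lower bound put $\delta=e^{-p'}/2$. Take a smooth $f$ supported in $[-\delta,\delta]^d$, with $0\le f\le\delta^{-d}$ and $\int f=1$. Then $\|f\|_p\le(2e)^d$.

On $B=(\delta,2]\times[-2,2]^{d-1}$ only positive values of $t$ contribute to $Hf$. Hence
$$\int_BHf\,\mathrm d\nu\ge\int_{2\delta}^1\frac{\mathrm dt}t=p' ,$$
and so $\|H\|_{p\to p}\ge c_d\,p'$.

The adjoint of $H$ is its conjugate by the reflection $x\mapsto-x$. Therefore $\|H\|_{p\to p}=\|H\|_{p'\to p'}\ge c_d\,p$. It remains to note that $p+p'=p^2/(p-1)$. ∎
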